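\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rgr}{r.grade}
\newcommand{\gd}{\operatorname{G-dim}}
\newcommand{\tExt}{\widehat{\Ext}{}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Db}{\mathsf{D}}
\newcommand{\Sg}{\mathsf{S}}
\newcommand{\lt}{\otimes^{\mathbf L}}
\newcommand{\op}{\mathrm{op}}

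\begin{document}

\title[Linked modules without self-extensions]{Linked modules of Gorenstein dimension zero without self-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Linkage of modules, Gorenstein dimension, reduced grade, Auslander--Reiten conjecture, Nakayama conjecture}

\begin{abstract}
Let $k$ be a field which is not algebraic over a finite field, for example $\mathbb Q$ or $\mathbb C$. We construct a finite dimensional Gorenstein $k$--algebra and a non-zero horizontally linked module of Gorenstein dimension zero which has no self-extensions in positive degrees. It follows that the Auslander--Reiten conjecture, the second conjecture of Tachikawa and the Nakayama conjecture fail in every characteristic. The recent counterexamples to these conjectures are in characteristic two. It also follows that, over a non-commutative algebra, the reduced grade of the linked module does not detect Gorenstein dimension zero.
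\end{abstract}

\maketitle

\section{Introduction}

Martsinkovsky and Strooker \cite{MS} defined linkage of modules, over semiperfect Noetherian rings which need not be commutative, by means of the operator $\lambda=\Omega\Tr$. For commutative rings, Dibaei and Sadeghi \cite{DS} related this operator to the reduced grade and to the Gorenstein dimension of Auslander and Bridger \cite{AB}. We start from two of their results on a horizontally linked module $M$ of finite G-dimension.
\begin{itemize}
\item[(a)] $\gd M=0$ if and only if $\rgr(\lambda M)=\infty$ \cite[Corollary 1.8]{DS}.
\item[(b)] If $\gd M=0$, then $\Ext^i(M,M)\cong\Ext^i(\lambda M,\lambda M)$ for all $i>0$ \cite[Proposition 2.9]{DS}.
\end{itemize}
In the generality of \cite{MS}, each statement leads to a classical problem. The proof of (a) uses depth, and the validity of (a) over finite dimensional algebras would imply the strong Nakayama conjecture \cite{CF}; see the proof of Corollary \ref{grade}. In (b), one asks whether all these groups can vanish for $M\neq0$. The Gorenstein projective conjecture \cite{LH} predicts that they cannot. It is a case of the Auslander--Reiten conjecture \cite{AR1}, according to which a module $M$ over an Artin algebra $\Lambda$ is projective if $\Ext^i_\Lambda(M,M\oplus\Lambda)=0$ for all $i>0$. The self-injective case is the second conjecture of Tachikawa \cite{Ta}.

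Schulz \cite{Sc} found modules over quantum exterior algebras whose self-extensions vanish in large degrees, but not in degree one. In September 2026, OpenAI \cite{O1,O2} disproved all the conjectures above over the field $\mathbb F_2(q,H_1,H_2)$ and its extensions. To our knowledge no counterexample has been given in any other characteristic, and in particular none over $\mathbb C$. Our main result is the following.

\begin{thm}\label{main}
Let $k$ be a field which is not algebraic over a finite field. There exist a finite dimensional Gorenstein $k$--algebra $\Lambda$ and a horizontally linked $\Lambda$--module $M$ with $\gd M=0$ such that
\[
\tExt^i_\Lambda(M,M)\cong
\begin{cases} k, & i=-1,0,\\ 0, & \text{otherwise.}\end{cases}
\]
In particular $M$ is not projective, and for all $i>0$
\[
\Ext^i_\Lambda(M,M\oplus\Lambda)=0=\Ext^i_{\Lambda^{\op}}(\lambda M,\lambda M\oplus\Lambda).
\]
\end{thm}

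The outline of the construction is due to \cite{O1,O2}. There, the tensor square of a module without self-extensions gives a bimodule with exactly two extension groups, three degrees apart. Two twists of the regular bimodule are mapped to it, and the fiber is used to form a triangular algebra. The bimodule and the two maps are obtained from a ten dimensional algebra in characteristic two, by an explicit Hochschild cocycle in \cite{O1} and by a trace obstruction in \cite{O2}. This is the part which we replace. We obtain the bimodule from a Mayer--Vietoris triangle, where the required map is present by construction, and we place the twists in a separate tensor factor. The resulting proof uses one parameter, works in every characteristic, and does not depend on the results of \cite{O1,O2}.

Two cases are not settled here. The first is that of fields algebraic over a finite field. The second is the Auslander--Reiten conjecture for commutative rings, which is the setting of \cite{DS}; see \cite{BM,Ly} for recent work on it. Our algebras are not commutative.

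In section 2, we compute self-extensions over a triangular algebra and record the effect of a twist. In section 3, we construct two small modules, and from them the bimodule with two extension groups (Proposition \ref{Y}). Theorem \ref{main} is proved in section 4. Section 5 contains the consequences for symmetric algebras (Corollary \ref{sym}), for the Nakayama conjecture (Corollary \ref{nak}) and for the reduced grade (Corollary \ref{grade}).

\medskip

From now on $k$ is as in Theorem \ref{main}, and $q\in k^\times$ is a fixed element of infinite order. Algebras are finite dimensional $k$--algebras, modules are finitely generated left modules, and $k$ acts centrally on bimodules. We write $D=\Hom_k(-,k)$.

Let $M$ be a module over an algebra $B$, with minimal projective presentation $P_1\to P_0\to M\to0$, and put $(-)^*=\Hom_B(-,B)$. The transpose $\Tr M$ is the cokernel of $P_0^*\to P_1^*$, and $\Omega M$ is the kernel of $P_0\to M$. The operator $\lambda=\Omega\Tr$ exchanges left and right modules.

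\begin{defn}
The module $M$ is \emph{horizontally linked} if $M\cong\lambda^2M$. It has \emph{G-dimension zero} if $\Ext^i_B(M,B)=0=\Ext^i_{B^{\op}}(\Tr M,B)$ for all $i>0$. Its \emph{reduced grade} is
\[
\rgr(M)=\inf\{i>0\mid \Ext^i_B(M,B)\neq0\}.
\]
Following \cite{DS}, a module of finite G-dimension is \emph{reduced G-perfect} if $\rgr(M)=\gd M$.
\end{defn}

By \cite[Theorem 2 and Proposition 3]{MS}, $M$ is horizontally linked if and only if it has no non-zero projective summand and $\Ext^1_{B^{\op}}(\Tr M,B)=0$.

An algebra is \emph{Gorenstein} if it has finite injective dimension over itself on both sides. A tensor product of Gorenstein algebras is Gorenstein \cite[Proposition 2.2]{AR2}. If $B_1$ and $B_2$ are Gorenstein and $F$ is a $(B_2,B_1)$--bimodule of finite projective dimension on both sides, then $\left(\begin{smallmatrix}B_1&0\\F&B_2\end{smallmatrix}\right)$ is Gorenstein \cite[Theorem 3.3]{Ch}. A module over this triangular algebra is a triple $(M_1,M_2,\,F\otimes_{B_1}M_1\to M_2)$; we omit the map when it is zero.

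Let $\Db(B)$ be the bounded derived category, and let $\Sg(B)$ be its quotient by the perfect complexes. For $X,X'\in\Db(B)$ put
\begin{gather*}
\Ext^i_B(X,X')=\Hom_{\Db(B)}(X,X'[i]),\qquad
\tExt^i_B(X,X')=\Hom_{\Sg(B)}(X,X'[i]),\\
\T^i_B(X,X')=H^i\bigl(\RHom_B(X,B)\lt_BX'\bigr).
\end{gather*}
If $B$ is Gorenstein, then $\RHom_B(X,B)$ is bounded, so the spaces $\T^i_B(X,X')$ are finite dimensional and vanish for $i\gg0$.

\begin{thm}[Buchweitz {\cite[\S\S4.4, 6.2, 6.3]{Bu}}]\label{buch}
Let $B$ be a Gorenstein algebra.
\begin{itemize}
\item[(i)] Every object of $\Sg(B)$ is isomorphic to a module of G-dimension zero. For such modules $\tExt^i_B=\Ext^i_B$ when $i>0$, and $(-)^*$ induces a duality between $\Sg(B)$ and $\Sg(B^{\op})$.
\item[(ii)] For $X,X'\in\Db(B)$ there is a natural long exact sequence
\begin{equation}\label{norm}
\cdots\to\T^i_B(X,X')\to\Ext^i_B(X,X')\to\tExt^i_B(X,X')\to\T^{i+1}_B(X,X')\to\cdots.
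\end{equation}
\end{itemize}
\end{thm}

We write $\boxtimes$ for the external tensor product over $k$. For Gorenstein algebras $B_1,B_2$, tensoring projective resolutions gives the K\"unneth formulas
\begin{equation}\label{kun}
\begin{aligned}
\Ext^*_{B_1\otimes B_2}(X_1\boxtimes X_2,X_1'\boxtimes X_2')&\cong\Ext^*_{B_1}(X_1,X_1')\otimes\Ext^*_{B_2}(X_2,X_2'),\\
\T^*_{B_1\otimes B_2}(X_1\boxtimes X_2,X_1'\boxtimes X_2')&\cong\T^*_{B_1}(X_1,X_1')\otimes\T^*_{B_2}(X_2,X_2').
\end{aligned}
\end{equation}

An object $F\in\Db(B\otimes B^{\op})$ is called \emph{two-sided perfect} if it is perfect both as a complex of left modules and as a complex of right modules. This property is preserved by shifts, cones and external products. We write $FX=F\lt_BX$. For two-sided perfect $F$ this defines exact functors on $\Db(B)$ and on $\Sg(B)$. A morphism $u:F\to F'$ induces a natural transformation, whose value at $X$ is denoted by $u_X$.

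\section{Triangular algebras and twists}

The first lemma is a form of \cite[Proposition ``Triangular conversion'']{O1}. We include a proof valid in all characteristics.

Let $B$ be a Gorenstein algebra and let $F$ be a $B$--bimodule which is projective on both sides. Put $\Lambda=\left(\begin{smallmatrix}B&0\\F&B\end{smallmatrix}\right)$, and define functors from $B$--modules to $\Lambda$--modules by
\[
E_1M=(M,FM,1),\qquad E_2M=(0,M).
\]
The functor $E_j$ is left adjoint to $(M_1,M_2,\mu)\mapsto M_j$. All four functors are exact and preserve projective modules, so the adjunctions pass to $\Db$ and to $\Sg$. In either category we therefore have
\begin{equation}\label{adj}
\begin{gathered}
\Hom(E_jX,E_jX')=\Hom(X,X'),\qquad \Hom(E_1X,E_2X')=0,\\
\Hom(E_2X,E_1X')=\Hom(X,FX').
\end{gathered}
\end{equation}

Work in one of the two categories, and let $v:X_2\to FX_1$ be a split monomorphism. Let $Q^i$ be the cokernel of the injective map
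\[
v_*:\Hom(X_2,X_2[i])\longrightarrow\Hom(X_2,FX_1[i]),
\]
and define
\begin{equation}\label{delta}
\delta^i:\Hom(X_1,X_1[i])\longrightarrow Q^i,\qquad f\longmapsto F(f)\circ v.
\end{equation}

\begin{lem}\label{glue}
Let $Z$ be a cone of the morphism $E_2X_2\to E_1X_1$ corresponding to $v$. For every $i$ there is an exact sequence
\begin{equation}\label{ses}
0\longrightarrow\coker\delta^{i-1}\longrightarrow\Hom(Z,Z[i])\longrightarrow\Ker\delta^i\longrightarrow0.
\end{equation}
If $v$ is given in $\Db(B)$, the sequences for $\Db$ and for $\Sg$ are compatible with the quotient functor.
\end{lem}

\begin{proof}
Apply $\Hom(E_jX_j,-)$ to the triangle $E_2X_2\to E_1X_1\to Z\to E_2X_2[1]$ and use \eqref{adj}. For $j=1$ we get $\Hom(E_1X_1,Z[i])\cong\Hom(X_1,X_1[i])$. For $j=2$, since $v_*$ is injective in every degree, we get $\Hom(E_2X_2,Z[i])\cong Q^i$. Under these isomorphisms, composition with $E_2X_2\to E_1X_1$ is $\delta^i$. Now apply $\Hom(-,Z)$ to the same triangle. Every step commutes with the quotient functor.
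\end{proof}

In $\Sg$ the bimodule may be replaced by a complex.

\begin{cor}\label{complex}
Let $B$ be Gorenstein, let $F$ be two-sided perfect, and let $v:X\to FX$ be a split monomorphism in $\Sg(B)$. Define $\delta^i$ by \eqref{delta} in $\Sg(B)$, with $X_1=X_2=X$. Then there are a Gorenstein algebra $\Lambda$ and an object $Z\in\Sg(\Lambda)$ for which \eqref{ses} is exact for every $i$.
\end{cor}

\begin{proof}
Let $P\to F$ be a resolution by finitely generated projective $B\otimes B^{\op}$--modules. Take a large even integer $n$ and put $F'=\coker(P^{-n-1}\to P^{-n})$. The terms of $P$ are projective on both sides and $F$ is two-sided perfect, so $F'$ is projective on both sides. There is a triangle
\[
P^{>-n}\longrightarrow F\longrightarrow F'[n]\longrightarrow P^{>-n}[1].
\]
Since $(B\otimes B)\otimes_BX'=B\otimes X'$, the complex $P^{>-n}\otimes_BX'$ is perfect for every $X'\in\Db(B)$. Hence $F\cong F'[n]$ as exact functors on $\Sg(B)$. Apply Lemma \ref{glue} to $F'$, with $X_1=X[n]$ and $X_2=X$.
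\end{proof}

For the rest of the paper, $A=k[x]/(x^2)$. For $c\in k^\times$, let $A_c$ be the bimodule which is $A$ as a left module, with right action $m\cdot x=c\,mx$. The functor $A_c\otimes_A-$ multiplies the action of $x$ by $c^{-1}$, and so it fixes the module $k$.

Let $B_0$ be a Gorenstein algebra and let $W$ be a $B_0$--module. Put
\begin{equation}\label{setup}
B=B_0\otimes A,\qquad X=W\boxtimes k,\qquad U_c=B_0\boxtimes A_c.
\end{equation}
The functor $U_q$ is restriction along an automorphism of $B$, and $U_qX=X$. By transport of structure it induces an automorphism $h$ of each of the spaces $\Ext^i_B(X,X)$, $\tExt^i_B(X,X)$ and $\T^i_B(X,X)$. This action commutes with the maps in \eqref{norm}, and in \eqref{kun} it affects only the factor belonging to $A$.

\begin{lem}\label{twist}
Assume that $\Ext^*_{B_0}(W,W)=k$. Let $H^i$ denote either $\Ext^i_B(X,X)$ or $\tExt^i_B(X,X)$. Then $H^i$ is finite dimensional, and $1-h$ is bijective on $H^i$ for $i\neq0$. On $H^0$, the kernel of $1-h$ is the one dimensional space $k\cdot1_X$, and this space is a complement of the image.
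\end{lem}

\begin{proof}
We have $\Ext^*_A(k,k)=k[y]$ and $\tExt^*_A(k,k)=k[y,y^{-1}]$, where $y$ is the class of $0\to k\to A\to k\to0$. As $h(y)=q^{-1}y$, we get $h(y^n)=q^{-n}y^n$ for all $n\in\mathbb Z$. By \eqref{norm}, $\T^i_A(k,k)\cong ky^{i-1}$ for $i\leq0$, and $\T^i_A(k,k)=0$ for $i>0$.

Since $q$ has infinite order, \eqref{kun} shows that $1$ is not an eigenvalue of $h$ on $\T^*_B(X,X)$. It also shows that $\Ext^*_B(X,X)=k[y]$, where the generalized eigenspace of $h$ for the eigenvalue $1$ is $k\cdot1_X$. All terms of \eqref{norm} are finite dimensional, and taking this generalized eigenspace is exact. So the generalized eigenspace in $\tExt^*_B(X,X)$ is also $k\cdot1_X$, and it is non-zero. The assertions follow.
\end{proof}

In both of our applications we use the morphism
\[
v_0=(1,-1):X\longrightarrow(U_1\oplus U_q)X=X\oplus X.
\]
For this morphism, $(f_1,f_2)\mapsto f_1+f_2$ identifies $Q^i$ with $H^i$, and then
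\begin{equation}\label{d0}
\delta^i=1-h.
\end{equation}

\section{A bimodule with two extension groups}

We begin with a triangular version of the example of Schulz. Let
\[
K=\begin{pmatrix}A&0\\A_1\oplus A_q&A\end{pmatrix}.
\]
This is a Gorenstein algebra of dimension $8$. Let $e_1,e_2$ be its diagonal idempotents, and let $a,b$ be the elements $1\in A_1$ and $1\in A_q$. A $K$--module is a pair of $A$--modules $M_1,M_2$ together with $k$--linear maps $a,b:M_1\to M_2$ such that $ax=xa$ and $bx=q\,xb$. Let $N$ be the module with $N_1=N_2=k$ and $a=b=1$.

\begin{lem}\label{N}
The space $\Ext^i_K(N,N)$ is one dimensional for $i=0,1$ and is zero otherwise. Moreover $\T^*_K(N,N)=0$.
\end{lem}

\begin{proof}
Take $B_0=W=k$ in \eqref{setup}. The map $E_2k\to E_1k$ corresponding to $v_0$ is injective with cokernel $N$. By Lemma \ref{glue}, \eqref{d0} and Lemma \ref{twist}, both $\Ext^*_K(N,N)$ and $\tExt^*_K(N,N)$ consist of $\Ker\delta^0$ in degree $0$ and $\coker\delta^0$ in degree $1$. In both categories this kernel and this cokernel are spanned by the identity of $k$. So the natural map $\Ext^*_K(N,N)\to\tExt^*_K(N,N)$ is bijective, and \eqref{norm} gives $\T^*_K(N,N)=0$.
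\end{proof}

The self-extension of $N$ comes from a bimodule. Let $\phi:K\to K[t]/(t^2)$ be the algebra homomorphism which multiplies the summand $A_q$ by $1+t$ and is the inclusion on the other summands. Let $K'$ be $K[t]/(t^2)$, with the usual right action of $K$ and with left action through $\phi$. The exact sequence of bimodules $0\to K\xrightarrow{t}K'\to K\to0$ defines a morphism
\[
\theta:K\longrightarrow K[1]
\]
in $\Db(K\otimes K^{\op})$. Its value $\theta_N$ is the class of the self-extension $N'=K'\otimes_KN$. Here $N'_1=N'_2=k[t]/(t^2)$, and $a-b$ acts as multiplication by $-t$.

Right multiplication by $a-b$ is an injective map $Ke_2\to Ke_1$. Let $L$ be its cokernel. Then $\pd L\leq1$, and for every $K$--module $M$
\begin{equation}\label{L}
\RHom_K(L,M)\cong\bigl(M_1\xrightarrow{\ a-b\ }M_2\bigr).
\end{equation}
Let $\pi:L\to N$ be the surjection which sends the class of $e_1$ to $1\in N_1$.

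\begin{lem}\label{pi}
The class $\theta_N$ spans $\Ext^1_K(N,N)$, and $\Ext^*_K(\Ker\pi,N)=0$.
\end{lem}

\begin{proof}
By \eqref{L}, $\Ext^i_K(L,N)$ is one dimensional for $i=0,1$ and is zero otherwise. No lift of $1\in N_1$ to $N'_1$ is annihilated by $a-b$. Hence $\pi$ does not lift to $N'$, that is, $\theta_N\circ\pi\neq0$. By Lemma \ref{N}, $\theta_N$ spans $\Ext^1_K(N,N)$ and
\[
\pi^*:\Ext^*_K(N,N)\longrightarrow\Ext^*_K(L,N)
\]
is bijective. The long exact sequence gives the last assertion.
\end{proof}

Now consider the Gorenstein algebra and the module
\[
C=\begin{pmatrix}k&0\\L&K\end{pmatrix},\qquad S=(k,N,\pi).
\]
Let $e\in C$ be the unit of $K$, so that $eS=N$.

\begin{lem}\label{S}
One has $\Ext^*_C(S,S)=k$.
\end{lem}

\begin{proof}
The module $P=C(1-e)=(k,L,1)$ is projective, and there is an exact sequence
\[
0\longrightarrow(0,\Ker\pi)\longrightarrow P\longrightarrow S\longrightarrow0.
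\]
The functor $M\mapsto(0,M)$ is exact, preserves projectives, and is left adjoint to multiplication by $e$. Thus $\Ext^*_C((0,\Ker\pi),S)=\Ext^*_K(\Ker\pi,N)=0$ by Lemma \ref{pi}. It follows that $\Ext^*_C(S,S)\cong\Hom_C(P,S)=k$.
\end{proof}

The left $K$--module $eC=L\oplus K$ is perfect. Put
\[
G=\RHom_K(eC,K),\qquad J=G\lt_KeC\cong\RHom_K(eC,eC).
\]
Here $G$ is a complex of $(C,K)$--bimodules and $J$ is a complex of $C$--bimodules. The functor $G\lt_K-\cong\RHom_K(eC,-)$ is right adjoint to multiplication by $e$. Let $\eta:C\to J$ be the canonical morphism, which induces the unit of this adjunction, and put
\[
\vartheta=(G\lt_K\theta\lt_KeC)\circ\eta:\ C\longrightarrow J[1].
\]

\begin{lem}\label{J}
The following statements hold.
\begin{itemize}
\item[(i)] The complex $J$ is two-sided perfect.
\item[(ii)] The space $\Ext^*_C(S,JS)$ has the basis $\eta_S,\vartheta_S$, in degrees $0$ and $1$.
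\item[(iii)] $\T^*_C(S,JS)=0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We have $eG\cong K$ and $(1-e)G\cong\RHom_K(L,K)$. So, as a left complex, $G$ is built by finitely many cones from the projective module $(0,K)$ and shifts of the simple module $(k,0)$. The latter has finite projective dimension, by the exact sequence
\[
0\longrightarrow(0,L)\longrightarrow C(1-e)\longrightarrow(k,0)\longrightarrow0.
\]
Hence $G$ is perfect over $C$. Since $eC$ is perfect over $K$, the complex $J$ is perfect on the left. On the right, $G$ is perfect over $K$, being the dual of a perfect complex, and $eC$ is projective over $C$. So $J$ is perfect on the right.

(ii) We have $JS=G\lt_KN$, and adjunction gives $\Ext^*_C(S,JS)\cong\Ext^*_K(N,N)$. This isomorphism sends $\eta_S$ to $1_N$ and $\vartheta_S$ to $\pm\theta_N$. Apply Lemmas \ref{N} and \ref{pi}.

(iii) Since $G$ is perfect over $C$, there are isomorphisms
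\[
\RHom_C(S,C)\lt_CG\cong\RHom_C(S,G)\cong\RHom_K(N,K)
\]
in the derived category of right $K$--modules. Tensoring with $N$ gives $\T^*_C(S,JS)\cong\T^*_K(N,N)$, which is zero by Lemma \ref{N}.
\end{proof}

The spaces $\Ext^*_C(S,S)$ and $\Ext^*_C(S,JS)$ look like the cohomology of $\mathbb C$ and of $\mathbb C\setminus\{0\}$. This analogy suggests imitating the Mayer--Vietoris computation of the cohomology of $\mathbb C^2\setminus\{0\}$, which is that of the three-sphere.

\begin{prop}\label{Y}
Put $B_0=C\otimes C$ and $W=S\boxtimes S$. Then $\Ext^*_{B_0}(W,W)=k$, and there are a two-sided perfect complex of $B_0$--bimodules $Y$ and a morphism $\varepsilon:B_0\to Y[3]$ with the following properties.
\begin{itemize}
\item[(i)] The space $\Ext^i_{B_0}(W,YW)$ is one dimensional for $i=0,3$ and is zero otherwise.
\item[(ii)] The class $\varepsilon_W\in\Ext^3_{B_0}(W,YW)$ is not zero.
\item[(iii)] $\T^*_{B_0}(W,YW)=0$.
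\end{itemize}
\end{prop}

\begin{proof}
The first assertion follows from Lemma \ref{S} and \eqref{kun}. Define $Y$ by the triangle
\begin{equation}\label{MV}
Y\longrightarrow(J\boxtimes C)\oplus(C\boxtimes J)\xrightarrow{\ (1\boxtimes\eta,\,-\eta\boxtimes1)\ }J\boxtimes J\xrightarrow{\ \partial\ }Y[1].
\end{equation}
It is two-sided perfect by Lemma \ref{J}(i). Let $\varepsilon$ be the composite
\[
B_0=C\boxtimes C\xrightarrow{\ \vartheta\boxtimes\vartheta\ }(J\boxtimes J)[2]\xrightarrow{\ \partial[2]\ }Y[3].
\]

Evaluate \eqref{MV} at $W$ and apply $\Ext^*_{B_0}(W,-)$. Put $V=k\eta_S\oplus k\vartheta_S$. By \eqref{kun} and Lemmas \ref{S} and \ref{J}(ii), the middle map becomes
\[
V\oplus V\longrightarrow V\otimes V,\qquad(u,u')\longmapsto u\otimes\eta_S-\eta_S\otimes u'.
\]
Its kernel is spanned by $(\eta_S,\eta_S)$, in degree $0$. Its cokernel is spanned by $\vartheta_S\otimes\vartheta_S$, in degree $2$. The long exact sequence gives (i). It also shows that $\partial$ does not annihilate $\vartheta_S\otimes\vartheta_S$, which is (ii).

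Finally, $\T^*_{B_0}(W,-)$ vanishes on $JS\boxtimes S$, on $S\boxtimes JS$ and on $JS\boxtimes JS$, by \eqref{kun} and Lemma \ref{J}(iii). So it vanishes on $YW$.
\end{proof}

\section{Linked modules without self-extensions}

In this section $B_0$, $W$, $Y$ and $\varepsilon$ are as in Proposition \ref{Y}, and $B$, $X$ and $U_c$ are as in \eqref{setup}. Thus $B=C\otimes C\otimes A$ is a Gorenstein algebra. We write $H^i=\tExt^i_B(X,X)$.

The bimodule $U_1\oplus U_q$ alone would leave a self-extension in degree one, because $1-h$ is not surjective on $H^0$. We remove it by means of the two-sided perfect complex
\[
I=Y[3]\boxtimes(A\otimes_kA).
\]
For $c\in k^\times$, consider the left $A$--linear map
\[
\kappa_c:A_c\longrightarrow A\otimes_kA,\qquad 1\longmapsto x\otimes1+c^{-1}(1\otimes x).
\]
It is a map of bimodules, since $\kappa_c(1)\,x=x\otimes x=c\,x\,\kappa_c(1)$. Its value at the module $k$ is the map $\iota:k\to A$ with $\iota(1)=x$, whatever $c$ is. Put
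\[
g_c=\varepsilon\boxtimes\kappa_c:U_c\longrightarrow I,\qquad\gamma=\varepsilon_W\boxtimes\iota:X\longrightarrow IX.
\]
Then $(g_c)_X=\gamma$ for every $c$.

\begin{lem}\label{I}
The space $I^i=\tExt^i_B(X,IX)$ is one dimensional for $i=-3,0$ and is zero otherwise. The space $I^0$ is spanned by $\gamma$.
\end{lem}

\begin{proof}
We have $IX=YW[3]\boxtimes A$ and $\Ext^*_A(k,A)=k\iota$. By \eqref{kun} and Proposition \ref{Y}(i),(ii), the assertions hold for $\Ext^i_B(X,IX)$. By \eqref{kun} and Proposition \ref{Y}(iii), $\T^*_B(X,IX)=0$. Now apply \eqref{norm}.
\end{proof}

Define $F$ by the triangle
\begin{equation}\label{F}
F\xrightarrow{\ p\ }U_1\oplus U_q\xrightarrow{\ (g_1,\,g_q)\ }I\longrightarrow F[1].
\end{equation}
It is two-sided perfect. The composite of $v_0$ with $(g_1,g_q)_X$ is $\gamma-\gamma=0$. So there is a morphism $v:X\to FX$ with $p_X\circ v=v_0$. As $v_0$ is a split monomorphism, so is $v$. Let $\delta^i:H^i\to Q^i$ be the maps \eqref{delta} for $v$, formed in $\Sg(B)$.

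\begin{prop}\label{key}
The following statements hold.
\begin{itemize}
\item[(i)] The map $\delta^i$ is bijective for $i\neq-2,0$.
\item[(ii)] The map $\delta^0$ is surjective, with one dimensional kernel.
\item[(iii)] The map $\delta^{-2}$ is injective, with one dimensional cokernel.
\end{itemize}
\end{prop}

\begin{proof}
Evaluate \eqref{F} at $X$ and apply $\tExt^*_B(X,-)$. In the resulting long exact sequence, $p_X$ maps $v_*H^i$ isomorphically onto the subspace $\{(f,-f)\}$ of $H^i\oplus H^i$. Dividing by these subspaces gives an exact sequence
\begin{equation}\label{les}
H^{i-1}\xrightarrow{\ \gamma^{i-1}\ }I^{i-1}\longrightarrow Q^i\xrightarrow{\ \overline p\ }H^i\xrightarrow{\ \gamma^i\ }I^i,
\end{equation}
where $\gamma^i$ is composition with $\gamma[i]$. Since $p$ is a natural transformation and $p_X\circ v=v_0$, formula \eqref{d0} gives
\begin{equation}\label{pd}
\overline p\circ\delta^i=1-h.
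\end{equation}
In particular $\gamma^i\circ(1-h)=0$.

For $i\neq0$ the map $1-h$ is bijective by Lemma \ref{twist}, so $\gamma^i=0$. The map $\gamma^0$ sends $1_X$ to $\gamma$, so it is surjective by Lemma \ref{I}. Hence $\Ker\gamma^0$ has codimension one in $H^0$. It contains $\im(1-h)$, which also has codimension one. Therefore, for every $i$,
\[
\im\overline p=\Ker\gamma^i=\im(1-h).
\]
Moreover, by \eqref{les} and Lemma \ref{I}, the space $\Ker\overline p\cong\coker\gamma^{i-1}$ is one dimensional for $i=-2$ and is zero for all other $i$.

For $i\neq-2$, the map $\overline p$ thus identifies $Q^i$ with $\im(1-h)$, and $\delta^i$ with the surjection $1-h:H^i\to\im(1-h)$. With Lemma \ref{twist} this proves (i) and (ii). For $i=-2$, the composite \eqref{pd} is bijective. So $\delta^{-2}$ is injective and $Q^{-2}=\im\delta^{-2}\oplus\Ker\overline p$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
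Apply Corollary \ref{complex} to $F$ and $v$. We obtain a Gorenstein algebra $\Lambda$ and an object $Z\in\Sg(\Lambda)$. By \eqref{ses} and Proposition \ref{key}, $\tExt^i_\Lambda(Z,Z)$ is one dimensional for $i=-1,0$ and is zero otherwise.

By Theorem \ref{buch}(i), $Z$ is isomorphic in $\Sg(\Lambda)$ to a module $M$ of G-dimension zero. Projective modules are zero in $\Sg(\Lambda)$, so we may assume that $M$ has no non-zero projective summand. Then $M$ is horizontally linked, and it is not projective because $\tExt^0_\Lambda(M,M)\neq0$. For $i>0$ we have $\Ext^i_\Lambda(M,\Lambda)=0$ and $\Ext^i_\Lambda(M,M)=\tExt^i_\Lambda(M,M)=0$.

The module $\lambda M$ also has G-dimension zero. The exact sequence
\[
0\longrightarrow M^*\longrightarrow P_0^*\longrightarrow\lambda M\longrightarrow0
\]
shows that $\lambda M\cong M^*[1]$ in $\Sg(\Lambda^{\op})$. The duality in Theorem \ref{buch}(i) gives
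\[
\tExt^i_{\Lambda^{\op}}(\lambda M,\lambda M)\cong\tExt^i_\Lambda(M,M),
\]
and the assertion on $\lambda M$ follows.
\end{proof}

\begin{rem}
The hypothesis on $k$ is used only through Lemma \ref{twist}. If $q$ is a root of unity, then $1-h$ has a kernel in infinitely many positive degrees, and the construction does not give a counterexample.
\end{rem}

\section{The Nakayama conjecture and the reduced grade}

The vanishing in Theorem \ref{main} in degrees below $-1$ allows us to pass to a symmetric algebra. The argument is the transfer principle of \cite{O2}.

\begin{cor}\label{sym}
There are a symmetric $k$--algebra $R$ and a non-projective $R$--module $M'$ such that $\Ext^i_R(M',M')=0$ for all $i>0$.
\end{cor}

\begin{proof}
Let $\Lambda$ and $M$ be as in Theorem \ref{main}. Let $R=\Lambda\ltimes D\Lambda$ be the trivial extension, which is symmetric, and put $M'=R\otimes_\Lambda M$. Since $\Lambda\otimes_RM'\cong M$, the module $M'$ is not projective.

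Let $i>0$. We have $\Tor_i^\Lambda(R,M)\cong D\Ext^i_\Lambda(M,\Lambda)=0$. As $D\Lambda\otimes_\Lambda M\cong D(M^*)$, change of rings gives
\[
\Ext^i_R(M',M')\cong\Ext^i_\Lambda\bigl(M,M\oplus D(M^*)\bigr)\cong\Ext^i_\Lambda(M,M)\oplus D\Tor_i^\Lambda(M^*,M).
\]
The first summand is zero. By \eqref{norm},
\[
\Tor_i^\Lambda(M^*,M)=\T^{-i}_\Lambda(M,M)\cong\tExt^{-i-1}_\Lambda(M,M)=0,
\]
so the second summand is zero too.
\end{proof}

The Nakayama conjecture asserts that an algebra with an injective resolution by projective modules is self-injective. The strong Nakayama conjecture asserts that a non-zero module $Z$ over an algebra $\Gamma$ has $\Ext^i_\Gamma(Z,\Gamma)\neq0$ for some $i\geq0$. The classical argument of M\"uller \cite{Mu} shows that both fail over $k$.

\begin{cor}\label{nak}
There is a $k$--algebra $\Gamma$ with the following properties.
\begin{itemize}
\item[(i)] The module $\Gamma$ has an injective resolution by projective modules, but $\Gamma$ is not self-injective.
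\item[(ii)] There is a simple $\Gamma$--module $Z$ with $\Ext^i_\Gamma(Z,\Gamma)=0$ for all $i\geq0$.
\end{itemize}
\end{cor}

\begin{proof}
With the notation of Corollary \ref{sym}, put $V=R\oplus M'$ and $\Gamma=\End_R(V)^{\op}$. Then $\Ext^i_R(V,V)=0$ for all $i>0$. The $\Gamma$--module $E=\Hom_R(V,R)$ is projective. It is also injective, since $E\cong DV$ and $V=\Hom_R(R,V)$ is a projective right $\Gamma$--module. Applying $\Hom_R(V,-)$ to an injective resolution of $V$, we get an exact sequence
\[
0\longrightarrow\Gamma\longrightarrow E^0\longrightarrow E^1\longrightarrow\cdots
\]
in which each $E^j$ is a summand of a direct sum of copies of $E$.

As $M'$ is not projective, $\Gamma$ has more simple modules than $R$. The socle of $E$ involves only as many simple modules as $R$ has. Hence some simple $\Gamma$--module $Z$ satisfies $\Hom_\Gamma(Z,E)=0$, and (ii) follows. Every simple module over a self-injective algebra embeds in the algebra, so $\Gamma$ is not self-injective.
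\end{proof}

We return to statement (a) of the introduction. The modules below are those of \cite[Example 3.2]{DS}, formed from a module of infinite grade.

\begin{cor}\label{grade}
Let $\Gamma$ be as in Corollary \ref{nak}. For every $n>0$ there is a horizontally linked, reduced G-perfect $\Gamma^{\op}$--module $M_n$ such that
\[
\rgr(M_n)=\gd M_n=\pd M_n=n\qquad\text{and}\qquad\rgr(\lambda M_n)=\infty.
\]
In particular, $\Gamma^{\op}$ has infinite finitistic dimension.
\end{cor}

\begin{proof}
Let $Z$ be any non-zero $\Gamma$--module with $\Ext^i_\Gamma(Z,\Gamma)=0$ for all $i\geq0$, and let $P_\bullet\to Z$ be its minimal projective resolution. Put $M_n=\Tr\Omega^{n-1}Z$. The sequence
\[
0\longrightarrow P_0^*\longrightarrow P_1^*\longrightarrow\cdots\longrightarrow P_n^*\longrightarrow M_n\longrightarrow0
\]
is exact, and it is a minimal projective resolution. Dualizing it, we find that $\Ext^i_{\Gamma^{\op}}(M_n,\Gamma)=0$ for $0<i<n$ and $\Ext^n_{\Gamma^{\op}}(M_n,\Gamma)\cong Z$. So $\rgr(M_n)=\gd M_n=\pd M_n=n$.

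The same resolution gives $\Tr M_n\cong\Omega^{n-1}Z$, and hence $\lambda M_n\cong\Omega^nZ$. Then $\lambda^2M_n\cong\Omega M_{n+1}\cong M_n$, so $M_n$ is horizontally linked. Finally, $\Ext^i_\Gamma(\lambda M_n,\Gamma)\cong\Ext^{n+i}_\Gamma(Z,\Gamma)=0$ for all $i>0$.
\end{proof}

\end{document}
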